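\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\para}[1]{\par\medskip\refstepcounter{equation}\noindent(\theequation)\ \textit{#1}\ }

\newcommand{\bC}{\mathbb{C}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\fre}{\mathfrak{e}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\frB}{\mathfrak{B}}
\newcommand{\frN}{\mathfrak{N}}
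\newcommand{\frL}{\mathfrak{L}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\sC}{\mathbf{C}}
\newcommand{\sX}{\mathbf{X}}
\newcommand{\sP}{\mathbf{P}}
\newcommand{\sx}{\mathbf{x}}
\newcommand{\scc}{\mathbf{c}}
\newcommand{\sg}{\boldsymbol{\gamma}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sym}{\mathrm{S}\,}

\begin{document}

\title{\textbf{The strong Macdonald theorem\\ with symmetric coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We extend the strong Macdonald theorem of Fishel, Grojnowski and
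Teleman, for every reductive Lie algebra $\frg$, from trivial coefficients to
all symmetric powers of the co-adjoint representation. This amounts to computing
the relative cohomology of $\frg[z,s,t]$, with one even and two odd variables.
It is a free module over the invariant polynomials, and it is the intersection
of two explicit free algebras, attached to a Cartan sub-algebra $\frh$ and to
$\frh/W$. We deduce a model for the Hochschild cohomology of $U(\frg[z]/z^n)$
which depends only on the Weyl group. The computation extends to all parahoric
sub-algebras of the loop algebra. The main step compares hard Lefschetz theorems
for a chain of Iwahori complexes.
\end{abstract}

\section*{Introduction}
Let $\frg$ be a reductive Lie algebra, $z$ an even variable and $s$ an odd one.
Fishel, Grojnowski and Teleman \cite{FGT} showed that the cohomologies of
$\frg[z]/z^n$ and $\frg[z,s]$ are free algebras on explicit generators, as Hanlon
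\cite{Ha} and Feigin \cite{Fe2} had predicted. This paper treats the same two Lie
algebras with coefficients in the whole symmetric algebra of the co-adjoint
representation (Theorems \ref{A} and \ref{B}). Theorems A and B of \cite{FGT} are
the parts of symmetric degree zero. They are not assumed, and the second of them
receives a new proof.

Adding these coefficients is the same as adding a second odd variable $t$. The
cohomology of $\frg[z,s,t]$ is no longer a free algebra, so the answer has to take
a different form. We prove that restriction to a Cartan sub-algebra $\frh$ is
injective, and that a co-chain on $\frh[z,s,t]$ is in the image exactly when it is
still a polynomial in the natural coordinates on the cotangent bundle of $\frh/W$.
In particular, the answer depends only on the action of the Weyl group $W$ on $\frh$.

The difficulty is to show that the cohomology is a \textit{free module} over the
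invariant polynomials; once this is known, everything reduces to $\fsl_2$. We
pass to the Iwahori sub-algebra, where the invariant polynomials are replaced by
all polynomials on $\frh$, and set the coordinates of $\frh$ to zero one at a time.
Each of the resulting complexes satisfies a hard Lefschetz theorem, with the same
centre of symmetry (\S\ref{lap}). A non-zero connecting homomorphism would move
that centre. Hence the coordinates form a regular sequence (\S\ref{free}). A
positivity argument supplies one more regular element, which settles the case of
$\fsl_2$ (\S\ref{rank}).

The K\"ahler identities behind the Lefschetz theorem go back to Frenkel, Garland and
Zuckerman \cite{FGZ}. For the complex of $\frg[z,s,t]$ itself they are due to Beem
and Garner \cite{BG}, as is the resulting formality. We need them for a larger family
of complexes, and give a complete proof; one calculation is placed in the Appendix.

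\section*{Definitions and Notation}
Vector spaces are complex, algebras are graded-commutative, and duals and
cohomologies are \textit{restricted}, that is, direct sums of weight spaces. The
coefficient of $z^n$ in a series $f$ is $f_n$, and $f'=df/dz$.

\para{Loop algebras.}\label{loop}
Fix Cartan and Borel sub-algebras $\frh\subset\frb\subset\frg$, with $\dim\frh=\ell$.
``Real'' refers to the split real form. Fix a real invariant symmetric form $(\ ,\ )$
on $\frg$ which is positive definite on the real part of $\frh$. Let
$\frL=\frg[z,z^{-1}]$, let $\frB=\frb+z\frg[z]$ be the Iwahori sub-algebra, and let
$\frN=[\frb,\frb]+z\frg[z]$.

Consider a derivation $D=\ad\xi+kz\,d/dz$ of $\frL$, with $k>0$ and $\xi\in\frh$ real,
whose eigenvalues on $\frB$ are non-negative. Let $\frl$ be its kernel and $\fru$ the sum
of its positive eigenspaces. Then $\frp=\frl\oplus\fru$ is a \textit{parahoric}
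sub-algebra containing $\frB$. The algebra $\frl$ is reductive, with Cartan sub-algebra
$\frh$ and Weyl group $W_\frl\subset W$. The main examples are $\frg[z]=\frg\oplus z\frg[z]$
and $\frB=\frh\oplus\frN$.

\para{The Koszul complex.}\label{kos}
Let $c$ be a generic element of $\fru$, and $X,Y,b$ generic elements of $\frp$. Their
coordinates in a basis of weight vectors are independent variables, called
\textit{letters}. Those of $X,Y$ are even and those of $c,b$ are odd. Let $C(\frp)$ be
the algebra of $\frl$-invariant polynomials in the letters, with the odd derivation
\begin{equation}\label{Q}
Qc=-\tfrac12[c,c],\qquad QX=-[c,X],\qquad QY=-[c,Y],\qquad Qb=-[c,b]-[X,Y].
\end{equation}
In terms of $\sC=c+sY$ and $\sX=X+sb$, this reads $Q\sC=-\frac12[\sC,\sC]$ and
$Q\sX=-[\sC,\sX]$. The cohomology of $C(\frp)$ is therefore
\[
H(\frp):=H^\bullet(\frp[s,t],\frl)=H^\bullet\bigl(\frp[s],\frl;\sym\frp[s]^*\bigr).
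\]
The differential preserves the \textit{$z$-weight}, the \textit{$s$-degree} (the number of
letters $Y,b$) and the \textit{$t$-degree}, or symmetric degree (the number of letters $X,b$).
It raises by one the \textit{length} (the number of all letters) and the \textit{ghost
number} (the number of letters $c$ minus the number of letters $b$).

\para{Two free algebras.}\label{two}
Let $\cF$ be the free algebra on the Taylor coefficients of four $\frh$-valued power series
$c,x,y,b$ in $z$, with $c,b$ odd. Let $\cF^\circ\subset\cF$ consist of the polynomials not
involving $c_0$. Restriction to $\frh$-valued variables, with $X\mapsto x$ and $Y\mapsto y$,
defines a homomorphism
\[
\rho:H(\frp)\longrightarrow\cF^\circ .
\]
Write $\cO=\bC[\frh]$ for the polynomials in $x_0$, and $\Delta=\prod_{\alpha>0}\alpha(x_0)$.

Let $P_1,\ldots,P_\ell$ be homogeneous free generators of $\bC[\frh]^W$. Put $\sx=x+sb$ and
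$\scc=c+sy$, and define series $\sP_i,\sg_i$ in $(z,s)$ by
\begin{equation}\label{coords}
\sP_i=P_i(\sx),\qquad \scc=\sum\nolimits_i\sg_i\,\nabla P_i(\sx).
\end{equation}
The Jacobian of the $P_i$ is a non-zero multiple of $\Delta$, so these series have
coefficients in $\cF[\Delta^{-1}]$. Let $\cG$ be the algebra generated by their
coefficients, and let $\tG=\cG[x_0,b_0]$.

The change of variables \eqref{coords} is triangular, with the Jacobian matrix or its
transpose on the diagonal. Hence $\tG$ is freely generated over $\bC[x_0,b_0]$ by the
coefficients of the $\sg_i$ and the coefficients of positive $z$-weight of the $\sP_i$.
These generators are $W$-invariant. By Solomon's theorem \cite{So}, $\bC[x_0,b_0]^W$ is freely
generated by the coefficients of the $P_i(x_0+sb_0)$. So $\cG$ is a free algebra, and
$\cG=\tG^W$. Finally, put
\begin{equation}\label{M}
\cM=\cF^\circ\cap\cG,\qquad\tM=\cF^\circ\cap\tG\qquad\text{inside }\cF[\Delta^{-1}].
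\end{equation}

\section{Statements}

\para{Background.}
The theorem of \cite{FGT} was carried over to other coefficients on the Iwahori algebra by
Frenkel and Teleman \cite{FT}, and to standard parahorics of twisted loop algebras by Slofstra
\cite{Sl}. These results concern one odd variable. With two odd variables and no $z$, one is
computing the invariant functions on the derived commuting scheme. The answer there was
conjectured in \cite{BFPRW}, and the problem was treated by Li, Nadler and Yun through Langlands
duality \cite{LNY}. Khan \cite{Kh} has computed the cohomology of $\fsl_2[z,w]/w^2$ with $w$
even, also using a depth argument.

The cohomology of $\frg[z,s,t]$ is known in physics as the Schur sector of $N=4$
Yang--Mills theory \cite{CLW}. It is the associated graded of a vertex algebra \cite{BG}.
Bonetti, Meneghelli and Rastelli \cite{BMR} proposed a free-field realisation of that vertex
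algebra, and of its filtration, in terms of $W$; our $\cG$ is the classical limit of their
free fields. For work on the vertex algebra side in type $A$, see \cite{AKM,He}. The
results below concern the Lie algebra cohomology itself, with all its gradings and in all types.

\para{Truncated algebras.}
Let $\frg_n=\frg[z]/z^n$, with $n\ge1$. Define an odd derivation $\partial_n$ of $\cF^\circ$ by
\[
\partial_nc=z^ny,\qquad\partial_nx=z^nb,\qquad\partial_ny=\partial_nb=0.
\]

\begin{maintheorem}\label{A}
The derivation $\partial_n$ preserves $\cM$, and there is an isomorphism of algebras
\[
H^\bullet(\frg_n;\sym\frg_n^*)\cong H^\bullet(\frg)\otimes H^\bullet(\cM,\partial_n).
\]
It respects the gradings if $x,c,b,y$ have cohomological degrees $0,1,1,2$, the symmetric
degree is the $t$-degree, and the weight is the $z$-weight plus $n$ times the $s$-degree.
\end{maintheorem}

\begin{remark}
Since $\frg_n\cong\frg_n^*$ as a module, the Duflo isomorphism in all degrees \cite{PT}
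identifies the left side with the Hochschild cohomology algebra of $U(\frg_n)$. That algebra
thus depends only on $(W,\frh)$ and $n$. For example, it is the same for
$\mathfrak{so}_{2m+1}$ and $\mathfrak{sp}_{2m}$.
\end{remark}

\para{The super-algebra.}
Theorem \ref{A} will be deduced from our main result.

\begin{maintheorem}\label{B}
For every reductive $\frg$, restriction to $\frh$ is an isomorphism of multi-graded algebras
\[
\rho:\ H^\bullet(\frg[z,s,t],\frg)=H^\bullet\bigl(\frg[z,s],\frg;\sym\frg[z,s]^*\bigr)
\xrightarrow{\ \sim\ }\cM=\cF^\circ\cap\cG .
\]
This algebra is a free module over the algebra $\bC[\frg]^\frg=\cO^W$ of invariant polynomials
in $X_0$.
\end{maintheorem}

Take $\frg=\fsl_2$ as an example. After rescaling $\sg$, we have $\sP=\sx^2=P+sB$ and
$\scc=\sg\sx$, with $\sg=\gamma+s\Pi$. Explicitly,
\begin{equation}\label{sl2}
P=x^2,\qquad B=2xb,\qquad c=\gamma x,\qquad y=\Pi x-\gamma b .
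\end{equation}
Besides those of $P$ and $B$, the algebra $\cM$ contains the coefficients of
\begin{equation}\label{sl2b}
\begin{aligned}
E&:=xc'=P\gamma'+\tfrac12P'\gamma, & J&:=xy=P\Pi-\tfrac12\gamma B,\\
T&:=xy'+bc'=J'-\tfrac12(P'\Pi-B\gamma'),\qquad & U&:=y^2=P\Pi^2-\Pi\gamma B .
\end{aligned}
\end{equation}
These satisfy relations, such as $J^2=PU$. The $W$-invariant $x_1^2=P_1^2/4P_0$ is not in $\cM$.

\begin{remark}\label{special}
In $s$-degree zero, $\cM$ is freely generated by the coefficients of $P_i(x)$ and
$dP_i(x)(c')$. This is Theorem B of \cite{FGT}; since $s$ and $t$ can be exchanged, it also
describes $t$-degree zero. In $z$-weight zero, $\cM$ is $\bC[x_0,y_0,b_0]^W$, which is the derived
Harish-Chandra isomorphism of \cite{BFPRW}. Both statements are checked in \eqref{checks}.
\end{remark}

\para{Parahoric sub-algebras.}
Theorem \ref{B} is the case $\frp=\frg[z]$ of the following.

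\begin{maintheorem}\label{C}
For every parahoric $\frp=\frl\oplus\fru$ as in \eqref{loop}, the map $\rho$ is an isomorphism of
$H^\bullet(\frp[s,t],\frl)$ onto $\tM^{W_\frl}$. This is a free module over
$\bC[\frl]^\frl=\cO^{W_\frl}$.
\end{maintheorem}

\noindent Freeness and injectivity also hold in Slofstra's twisted setting.

\begin{theorem}\label{tw}
Let $\sigma$ be a diagram automorphism of a simple $\frg$, and let $\frp=\frl\oplus\fru$ be any
parahoric of the twisted loop algebra $\frL^\sigma$ containing the standard Iwahori sub-algebra.
Then $H^\bullet(\frp[s,t],\frl)$ is free over $\bC[\frl]^\frl$, and its restriction to the abelian
sub-algebra $\frh[z]^\sigma[s,t]$ is injective.
\end{theorem}

\begin{remark}
We do not obtain algebra generators for $\cM$, nor a closed formula for its Poincar\'e series.
Some bound on the number of variables is needed in Theorem \ref{B}: with two even and three odd
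variables, restriction to $\frh$ has a kernel for $\mathfrak{so}_7$ \cite{Ch}.
\end{remark}

\section{Proof of the truncated case}
We deduce Theorem \ref{A} from Theorem \ref{B} and the following statement, which is proved in
\eqref{formproof}. Write $C=C(\frg[z])$, and define $\partial_n$ on $C$ by the same formulae as on
$\cF^\circ$. It squares to zero and, by \eqref{Q}, anti-commutes with $Q$.

\begin{lemma}\label{formal}
There is a homogeneous odd derivation $Q'$ of $C$, of square zero and anti-commuting with $Q$ and
$\partial_n$, for which the natural maps
\[
(C,Q)\longleftarrow(\ker Q',Q)\longrightarrow\bigl(H(C,Q'),0\bigr)
\]
are quasi-isomorphisms.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{A}]
The map $\rho$ commutes with $\partial_n$, so $\partial_n$ preserves $\cM$. Both $Q$ and $\partial_n$
preserve the weight and the $t$-degree. When these are fixed, $C$ is finite-dimensional, so all the
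filtrations below are finite.

We use Feigin's resolution of $\frg_n$, as in \cite[\S2]{FGT}. The polynomials in the $c_k$ and $X_k$
with $k<n$ form a sub-complex of $(C,Q+\partial_n)$, which computes $H^\bullet(\frg_n,\frg;\sym\frg_n^*)$.
Filter by length. The leading differential is $\partial_n$, which pairs off all the remaining letters.
So the inclusion of this sub-complex is a quasi-isomorphism.

The maps in Lemma \ref{formal} are algebra maps commuting with $\partial_n$. Filtering by $s$-degree shows
that they remain quasi-isomorphisms when $\partial_n$ is added to the three differentials. On
$Q$-cohomology they identify $H(C,Q')$ with $H(C,Q)=\cM$, compatibly with products and with $\partial_n$.
Hence $H^\bullet(\frg_n,\frg;\sym\frg_n^*)\cong H^\bullet(\cM,\partial_n)$. Since the reductive algebra
$\frg$ is both a sub-algebra and a quotient of $\frg_n$, the absolute cohomology is the tensor product of
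the relative one with $H^\bullet(\frg)$.
\end{proof}

\section{The Laplacian and the Lefschetz operator}\label{lap}
Fix $\frp$ and $D$ as in \eqref{loop}, and a subspace $\fre$ of the centre of $\frl$, defined over the
reals. Let $K(\fre)$ be the quotient complex of $C(\frp)$ obtained by restricting the variables to
\[
c,\,b\in\fru,\qquad X\in\fre\oplus\fru,\qquad Y\in\frp .
\]
This is compatible with \eqref{Q}, because $[X,Y]\in\fru$. We prove a hard Lefschetz theorem for every
$K(\fre)$.

\para{The metric.}
Extend $(\ ,\ )$ to $\frL$ by taking constant terms in $z$. Let $u\mapsto u^\top$ be the Chevalley
anti-involution of $\frL$. It fixes $\frh$ and inverts $z$, and $(u,v^\top)$ is positive definite on the real
form. Choose a real orthonormal basis $e_i$, $i\in I$, of weight vectors, which contains a basis of $\fre$
and satisfies $e_i^\top=e_{\bar\imath}$ for an involution $i\mapsto\bar\imath$. Write $De_i=d_ie_i$, and split
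$I=I_-\sqcup I_0\sqcup I_+$ by the sign of $d_i$. The real numbers $f_{ijk}=([e_i,e_j],e_k)$ are totally skew,
vanish unless $d_i+d_j+d_k=0$, and satisfy $f_{\bar\imath\bar\jmath\bar k}=-f_{ijk}$.

The letters are $c^i,b^i,X^i,Y^i$ for $i\in I_+$, the coordinates $y^i$ of $Y$ for $i\in I_0$, and the
coordinates $x^i$ of $X$ for $e_i\in\fre$. Give the polynomials the hermitian metric in which $\|1\|=1$ and
the adjoint of multiplication by a letter $\phi$ is $\|\phi\|^2\,\partial/\partial\phi$, where
\[
\|c^i\|^2=1/d_i,\qquad\|b^i\|^2=d_i,\qquad\|x^i\|^2=\|y^i\|^2=\tfrac12\quad\text{for }e_i\in\fre,
\]
and all other letters have norm $1$. For the letters $c$, this is the metric of \cite{FGT}. It is invariant
under the compact form of $\frl$, so adjoints of $\frl$-invariant operators preserve $K(\fre)$. The subspaces of
$K(\fre)$ of fixed $z$-weight and length are finite-dimensional. Hence, with the Laplacian
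$\square=\{Q,Q^*\}$ and $\cH=\ker\square$, we have $K(\fre)=\cH\oplus\cH^\perp$ and $\cH\cong H(K(\fre))$.

\para{The Lefschetz operator.}
Define two mutually adjoint even derivations
\[
L=\sum_{i\in I_+}d_i\,c^i\frac{\partial}{\partial b^i},\qquad
\Lambda=\sum_{i\in I_+}d_i^{-1}\,b^i\frac{\partial}{\partial c^i}.
\]
Thus $Lb=Dc$ and $\Lambda c=D^{-1}b$, and $[L,\Lambda]$ is the ghost number. We have $[L,Q]=0$, because
$QLb=-[c,Dc]=LQb$ and both products kill $c,X,Y$.

Let $\tau$ be the algebra automorphism given by $\tau X=X$, $\tau Y=-Y$, $\tau c=D^{-1}b$, $\tau b=Dc$. It is a
unitary involution, and
\begin{equation}\label{Qprime}
Q':=[\Lambda,Q]=\tau Q\tau .
\end{equation}
Indeed, both sides are derivations. Both send $\phi=X,Y,b$ to $-[D^{-1}b,\phi]$. Since $D$ is a derivation of
$\frL$, both send $c$ to $D^{-1}\bigl([X,Y]-[Dc,D^{-1}b]\bigr)$.

\begin{theorem}\label{kahler}
On $K(\fre)$ we have $Q'^2=\{Q,Q'\}=\{Q,Q'^*\}=0$ and $\{Q',Q'^*\}=\square$. The Laplacian commutes with $L$ and
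$\Lambda$.
\end{theorem}

\noindent For the proof, we identify $Q+Q'^*$ with a semi-infinite differential.

\para{The operator $\cQ$.}\label{ops}
For $i\in I_+$, let $c^i,b^i,X^i,Y^i$ act by multiplication, and put
\[
c^{\bar\imath}=\frac{\partial}{\partial b^i},\qquad b^{\bar\imath}=\frac{\partial}{\partial c^i},\qquad
X^{\bar\imath}=-\frac{\partial}{\partial Y^i},\qquad Y^{\bar\imath}=\frac{\partial}{\partial X^i}.
\]
For $i\in I_0$, put
\[
X^{\bar\imath}=-\frac{\partial}{\partial y^i},\quad Y^i=y^i\quad(e_i\notin\fre);\qquad
X^i=x^i-\frac12\frac{\partial}{\partial y^i},\quad Y^i=y^i+\frac12\frac{\partial}{\partial x^i}\quad(e_i\in\fre).
\]
In the directions of $\fre$, this is the regular representation of the Weyl algebra; it is what allows both
$x^i$ and $y^i$ to be present. In all cases, the only non-zero brackets are
$\{b^i,c^{\bar\imath}\}=[Y^i,X^{\bar\imath}]=1$. Define
\begin{equation}\label{BRST}
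\cQ=-\sum f_{ijk}\left(\tfrac12\,c^ic^jb^k+c^iX^jY^k\right),
\end{equation}
omitting all terms in which a $c$ or a $b$ has its index in $I_0$. Because $d_i+d_j+d_k=0$, the factors in each
remaining term commute in the graded sense, and each term has an index in $I_+$ and one in $I_-$. The sum is
$\frl$-invariant, and finite on any polynomial.

\begin{lemma}\label{sum}
$\cQ=Q+Q'^*$.
\end{lemma}
\begin{proof}
Write $\cQ=\cQ_++\cQ_-$, where $\cQ_\pm$ changes length by $\pm1$. The part $\cQ_+$ consists of the terms with
exactly one derivative. It is a derivation, and its values on the letters are \eqref{Q}. So $\cQ_+=Q$.

For an operator $F$, put $F^\sharp=\tau F^*\tau$. This reverses products. By the choice of norms,
\begin{equation}\label{sharp}
(c^i)^\sharp=c^{\bar\imath},\qquad(b^i)^\sharp=b^{\bar\imath},\qquad
(X^i)^\sharp=Y^{\bar\imath},\qquad(Y^i)^\sharp=X^{\bar\imath},
\end{equation}
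the last two holding also for $i\in I_0$. Thus $c^ic^jb^k$ goes to $-c^{\bar\imath}c^{\bar\jmath}b^{\bar k}$, and
$c^iX^jY^k$ goes to $c^{\bar\imath}X^{\bar k}Y^{\bar\jmath}$. Since
$f_{ijk}=-f_{\bar\imath\bar\jmath\bar k}=f_{\bar\imath\bar k\bar\jmath}$, we get $\cQ^\sharp=\cQ$. Comparing lengths gives
$\cQ_-=Q^\sharp$, which is $Q'^*$ by \eqref{Qprime}.
\end{proof}

\begin{lemma}\label{square}
$\cQ^2=0$ on $K(\fre)$.
\end{lemma}
\noindent This is the usual cancellation of anomalies \cite{Fe1,FGZ}. It is verified in the Appendix.

\begin{proof}[Proof of Theorem \ref{kahler}]
By \eqref{Qprime}, $Q'^2=0$ and $\{Q,Q'\}=[\Lambda,Q^2]=0$. The length-preserving part of $\cQ^2$ is $\{Q,Q'^*\}$, so
this vanishes. The adjoint of \eqref{Qprime} is $[L,Q^*]=-Q'^*$. Hence $[L,\square]=-\{Q,Q'^*\}=0$, and
$[\Lambda,\square]=0$ by adjunction. Finally, $[L,Q']=[[L,\Lambda],Q]=Q$, so $[\Lambda,Q'^*]=-Q^*$. Commuting $\Lambda$ with
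$\{Q,Q'^*\}=0$ gives $\{Q',Q'^*\}=\{Q,Q^*\}$.
\end{proof}

It follows that $Q,Q^*,Q',Q'^*$ commute with $\square$, kill $\cH$ and preserve $\cH^\perp$. Moreover, $L$ and $\Lambda$
generate a locally finite action of $\fsl_2$ on $\cH$, which gives the following.

\begin{corollary}\label{HL}
For $g\ge0$, the operator $L^g$ maps the part of $H(K(\fre))$ of ghost number $-g$ isomorphically onto the part of
ghost number $g$. \qed
\end{corollary}

\para{Proof of Lemma \ref{formal}.}\label{formproof}
The argument is that of \cite{DGMS}, as used in \cite{BG}. For $\frp=\frg[z]$, multiplying $X$ and $b$ by $z$
identifies $C$ with $K(0)$, and leaves the formulae for $Q$ and $\partial_n$ unchanged. On letters, $[\Lambda,\partial_n]=0$.
So $Q'=[\Lambda,Q]$ anti-commutes with $\partial_n$. By Theorem \ref{kahler}, $\ker Q'=\cH\oplus\operatorname{im}Q'$. The
summand $\operatorname{im}Q'$ is preserved by $Q$ and by the contracting homotopy $Q^*\square^{-1}$. Therefore all three
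complexes in the lemma have cohomology $\cH$, and the maps induce the identity on it. \qed

\section{Freeness and descent}\label{free}
Until \eqref{desc} we take $\frp=\frB$, so $\fre$ can be any real subspace of $\frh$. We write $x_0,y_0,b_0$ also for the
$\frh$-components of $X_0,Y_0,b_0$. Their coordinates are co-cycles. So is $J_1=(X_0,Y_1)+(X_1,Y_0)$.

\begin{proposition}\label{reg}
Let $\fre'\subset\fre$ be a hyperplane, with real equation $\lambda$. Multiplication by $\lambda(x_0)$ is injective on
$H(K(\fre))$, and its co-kernel is $H(K(\fre'))$.
\end{proposition}
\begin{proof}
The exact sequence
\[
0\longrightarrow K(\fre)\xrightarrow{\ \lambda(x_0)\ }K(\fre)\longrightarrow K(\fre')\longrightarrow0
\]
preserves $z$-weight and ghost number, and commutes with $L$. Fix the $z$-weight. The ghost number is then bounded,
because the letters $c$ and $b$ have positive $D$-weight and no letter has negative $D$-weight.

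Let $Z$ be the kernel of the first map on cohomology, and $Z'$ the co-kernel of the second. By Corollary \ref{HL}, $L^g$
gives isomorphisms $Z^{-g}\cong Z^g$ and $Z'^{-g}\cong Z'^g$. The connecting homomorphism gives $Z'^g\cong Z^{g+1}$. So the
finite set $\{g:Z^g\ne0\}$ is symmetric about $0$ and also about $1$. It must be empty, and $Z=Z'=0$.
\end{proof}

\begin{proposition}\label{heis}
Multiplication by $J_1$ is injective on $H(K(0))$, provided $\frg\ne0$.
\end{proposition}
\begin{proof}
With the operators of \eqref{ops}, let
\[
\cJ_\pm=\sum\nolimits_{i,j\in I}(z^{\mp1}e_i,e_j)\,X^iY^j .
\]
We use a standard consequence of Wick's formula: the normally ordered bilinears in $X,Y$ attached to homogeneous
endomorphisms of $\frL$ obey the commutation relations of those endomorphisms, up to additive scalars. Here $\cJ_\pm$ is
attached to multiplication by $z^{\mp1}$. Let $\theta(u)$ be attached to $\ad u$, for $u\in\frL$. Then $[\cJ_-,\cJ_+]$ and
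$[\cJ_\pm,\theta(u)]$ are scalars. The latter vanishes for $u\in[\frL,\frL]$, by the Jacobi identity, and for central $u$,
since then $\theta(u)=0$. So it always vanishes, and $\cJ_\pm$ act on $K(0)$ and commute with $\cQ$.

The operator $\cJ_+$ raises the $z$-weight by one, so it has no term with two derivatives. Its terms without derivatives give
multiplication by $J_1$, which we call $A$. Its other terms preserve length, kill $1$ and commute with $\tau$; call their sum
$\Theta^*$. By \eqref{sharp}, $\cJ_-=\cJ_+^\sharp$. As $\tau A\tau=-A$, we obtain
\[
\cJ_+=A+\Theta^*,\qquad\cJ_-=-A^*+\Theta,\qquad[\cJ_-,\cJ_+]=-\|J_1\|^2\ne0,
\]
the scalar being found by applying the commutator to $1$.

By Theorem \ref{kahler}, $\{\cQ,Q^*\}=\square$. So $\cQ$ is zero on $\cH$ and acyclic on $\cH^\perp$. An operator $F$ commuting with
$\cQ$ therefore acts on $H(K(0),\cQ)\cong\cH$ by its compression $\bar F=\mathrm{pr}_\cH\circ F|_\cH$. In particular,
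$\bar\cJ_\pm$ have the same commutator as $\cJ_\pm$. Separating that relation by length gives
\[
[\bar\Theta,\bar A]=0,\qquad[\bar A^*,\bar A]+[\bar\Theta^*,\bar\Theta]=\|J_1\|^2 .
\]
Now $\bar A$ is multiplication by $J_1$ on $H(K(0),Q)\cong\cH$. Its kernel is preserved by $\bar\Theta$, which lowers the
$z$-weight. If the kernel is non-zero, it contains some $v\ne0$ with $\bar\Theta v=0$. The second relation then reads
$-\|\bar A^*v\|^2-\|\bar\Theta^*v\|^2=\|J_1\|^2\|v\|^2$, which is impossible.
\end{proof}

\para{Localisation.}
For a parahoric $\frp$, let $C'(\frp)$ be the complex of $\frh$-invariant polynomials in $c\in\frN$, $X\in\frB$ and
$Y,b\in\frp$, with differential \eqref{Q}. Thus $C'(\frB)=C(\frB)$. For a positive root $\alpha$, let
$\frg_\alpha\cong\fsl_2\oplus\ker\alpha$ be spanned by $\frh$ and the root spaces for $\pm\alpha$, and put
$\Delta_\alpha=\Delta/\alpha(x_0)$.

\begin{lemma}\label{loc}
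In $K(\frh)$ and in $C'(\frp)$, restriction to $\frh$-valued variables is a quasi-isomorphism after inverting $\Delta$.
Restriction to $\frg_\alpha$-valued variables is a quasi-isomorphism after inverting $\Delta_\alpha$.
\end{lemma}
\begin{proof}
Filter by the number of letters other than $x_0$. This number is bounded once the $z$-weight and $s$-degree are fixed: the
number of letters $Y,b$ is then fixed, their $D$-weights are bounded below, and the remaining letters have positive $D$-weight.
If $e_i$ has $\frh$-weight $\beta$, the leading differential is
\[
X^i\mapsto\beta(x_0)\,c^i,\qquad b^i\mapsto-\beta(x_0)\,Y^i .
\]
When $\beta(x_0)$ is invertible, these letters form a tensor factor whose cohomology is the constants. So the restrictions are
quasi-isomorphisms on the associated graded complexes.
\end{proof}

\begin{proposition}\label{iwa}
$H(\frB)$ is a free module over $\cO$, and over $\cO[J_1]$. The map $\rho$ is injective on it, and identifies $H(\frB)[\Delta^{-1}]$ with
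$\cF^\circ[\Delta^{-1}]$.
\end{proposition}
\begin{proof}
We may assume $\frg\neq0$. By Propositions \ref{reg} and \ref{heis}, the coordinates of $x_0$, followed by $J_1$, are a regular sequence on $H(K(\frh))$. They
have $t$-degree one and the module is non-negatively graded, so it is free over $\cO[J_1]$. By Lemma \ref{loc}, it therefore
injects into $\cF^\circ/(b_0)$.

Filter $C(\frB)$ and $\cF^\circ$ by the powers of the nilpotent ideal $(b_0)$. The first spectral sequence has
$E_1=H(K(\frh))\otimes\bigwedge\frh^*$. This injects into the $E_1$ term of the second, whose differentials are all zero. So the first
sequence collapses at $E_1$, which proves freeness and injectivity. The last assertion is Lemma \ref{loc}.
\end{proof}

\para{Descent to a parahoric.}\label{desc}
From now on we regard $H(\frB)$ as a sub-algebra of $\cF^\circ$. Let $\frp=\frl\oplus\fru$ be a parahoric and put
$\frb_\frl=\frB\cap\frl$, a Borel sub-algebra of $\frl$. We need one known fact. If $V$ is a direct sum of finite-dimensional simple
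$\frl$-modules, then
\begin{equation}\label{GR}
H^q\bigl(\frb_\frl,\frh;\bC[\frb_\frl]\otimes V\bigr)=
\begin{cases}\cO\otimes_{\cO^{W_\frl}}(\bC[\frl]\otimes V)^\frl,&q=0,\\0,&q>0.\end{cases}
\end{equation}
This is Bott's reciprocity \cite{Bo}, combined with the cohomology of the structure sheaf of the Grothendieck--Springer
resolution; for the latter, see the end of \cite[\S4]{FGT}.

\begin{proposition}\label{descent}
The restriction $H(\frp)\to H(\frB)$ is a split injection of $\cO^{W_\frl}$-modules. Its image consists of the $W_\frl$-invariant
elements of $H(\frB)$. In particular, $H(\frp)$ is free over $\cO^{W_\frl}$.
\end{proposition}
\begin{proof}
Let $V$ be the polynomial algebra in $c,X\in\fru$ and $Y,b\in\frp$. Then $C(\frp)=(\bC[\frl]\otimes V)^\frl$, while $C'(\frp)$ is the
relative Koszul complex of $(\frb_\frl,\frh)$ with coefficients in the complex $\bC[\frb_\frl]\otimes V$. Filter by the ghost number in
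$V$, which is bounded in each $z$-weight and $s$-degree. Then \eqref{GR} gives
\begin{equation}\label{base}
H(C'(\frp))=\cO\otimes_{\cO^{W_\frl}}H(\frp).
\end{equation}

Let $\Delta_\frl\in\cO$ be the determinant of $\ad X$ on $\frp/\frB=\frl/\frb_\frl$. Up to sign, it is the product of the positive roots
of $\frl$. We claim that multiplication by $\Delta_\frl$ on \eqref{base} factors, $\cO$-linearly, through the restriction to $H(\frB)$.
The construction is a co-chain version of a Gysin map.

Let $\cS$ be the polynomial algebra in $X\in\frB$ and $Y,b\in\frp$, with differential $b\mapsto-[X,Y]$. So $C'(\frp)$ is the Koszul
complex of $(\frB,\frh)$ with coefficients in $\cS$. Let $\bar Y,\bar b$ be the images of $Y,b$ in $\frp/\frB$. Adjoin an odd variable
$\eta\in\frp/\frB$, with differential $\eta\mapsto\bar Y$. Then $\bar b+\ad(X)\eta$ is closed. Let $\omega$ be the product of its coordinates,
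and $\omega_0$ the product of the coordinates of $\bar b$. There is a commutative diagram of complexes
\[
\begin{array}{ccccc}
\cS&\xrightarrow{\ \cdot\,\omega\ }&\cS[\eta]&\xrightarrow{\ \int\ }&\cS\\[2pt]
\big\downarrow&&\big\downarrow&&\\[2pt]
\cS/(\bar Y,\bar b)&\xrightarrow{\ \cdot\,\omega_0\ }&\cS/(\bar Y).&&
\end{array}
\]
Here $\int$ takes the coefficient of the top monomial in $\eta$. The second vertical map sets $\eta=0$; it is a Koszul resolution, so a
quasi-isomorphism. The elements $\omega$, $\omega_0$ and the top monomial transform by the same character of $\frB$. After twisting the middle
column by its inverse, all the maps are $\frB$-equivariant. The top row composes to $\Delta_\frl$. The bottom left corner has
$(\frB,\frh)$-cohomology $H(\frB)$. Taking $(\frB,\frh)$-cohomology of the diagram proves the claim.

The map $f\mapsto\sum_w\mathrm{sgn}(w)\,wf\big/\bigl(|W_\frl|\Delta_\frl\bigr)$, from $\cO$ to $\cO^{W_\frl}$, is $\cO^{W_\frl}$-linear and sends
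$\Delta_\frl$ to $1$. Combined with the claim, it gives a left inverse of $H(\frp)\to H(\frB)$. Since $\cO$ is free over $\cO^{W_\frl}$,
Proposition \ref{iwa} shows that $H(\frp)$ is projective. Being non-negatively graded, it is free.

The elements of $H(\frp)\subset\cF^\circ$ are $W_\frl$-invariant. By \eqref{base} and Lemma \ref{loc}, and on taking invariants,
$H(\frp)[\Delta^{-2}]=\cF^\circ[\Delta^{-2}]^{W_\frl}$. So any invariant $f\in H(\frB)$ has $\Delta^{2m}f\in H(\frp)$ for some $m$. As $H(\frp)$ is
a direct summand of a torsion-free module, $f\in H(\frp)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tw}]
Replace $\frL$ and $\frh$ by $\frL^\sigma$ and $\frh^\sigma$. Corollary \ref{HL} used only the grading, the invariant form, and a real
Chevalley anti-involution with $(u,v^\top)$ positive definite. These exist for $\frL^\sigma$ \cite[Theorems 8.3 and 11.7]{Ka}. So Proposition
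\ref{reg} holds. The zero weight space of $\frh^\sigma$ in $\frp$ is the abelian algebra $\frh[z]^\sigma$. Hence Lemma \ref{loc} holds for
restriction to it, with $\Delta$ the product of the non-zero $\frh^\sigma$-weights of $\frg$. The proof of Proposition \ref{iwa}, with $J_1$
omitted, now gives the theorem for the Iwahori algebra. The splitting in Proposition \ref{descent} used only that $\frB$ is the inverse image
of a Borel sub-algebra of $\frl$, and it gives the general case.
\end{proof}

\section{Rank one and proof of Theorems \ref{B} and \ref{C}}\label{rank}
By Proposition \ref{descent} and the equality $\tG^W=\cG$, both theorems follow once we show that $H(\frB)=\tM$.

\para{The case of $\fsl_2$.}
Let $\frg=\fsl_2$, with $\frb$ upper triangular and $(u,v)=\frac12\operatorname{tr}uv$, and write $H=H(\frB)$. We use the notation of \eqref{sl2}
and \eqref{sl2b}. Here the form is applied pointwise in $(z,s)$. The coefficients of $(\sX,\sX)$, $(\sX,\sC')$, $(X,Y)$ and $(Y,Y)$ are
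co-cycles. So $H$ contains the coefficients of $P,B,E,T,J,U$, as well as $x_0,y_0,b_0$.

\begin{lemma}
$H\subset\tG$.
\end{lemma}
\begin{proof}
We restrict to a Kostant section. Put $\sx_0=x_0+sb_0$, and let $\kappa$ be the substitution
\[
\sX=\begin{pmatrix}\sx_0&1\\ \sP-\sx_0^2&-\sx_0\end{pmatrix},\qquad\sC=\sg\,\sX .
\]
These are $\frB$-valued, with coefficients in $\tG$, and $[\sC,\sC]=[\sC,\sX]=0$. So $\kappa$ kills the co-boundaries of the absolute Koszul
complex, in which $c$ ranges over $\frB$. Since $C(\frB)$ is a sub-complex of that one, we obtain a homomorphism $\kappa:H\to\tG$.

The map $\rho$ is the substitution $\sX=\mathrm{diag}(\sx,-\sx)$, $\sC=\sg\sX$. Both substitutions fix $x_0$ and have $(\sX,\sX)=\sP$. So, for
$\partial=\partial_z$ or $\partial_s$, both give $(\sX,\partial\sC)$ the value $\sP\,\partial\sg\pm\frac12\sg\,\partial\sP$, the sign depending only
on $\partial$. Hence $\kappa$ and $\rho$ agree on $x_0$ and on the coefficients of $P,B,E,J$. Together with $x_0^{-1}$, these generate
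$\cF^\circ[x_0^{-1}]=H[x_0^{-1}]$. Therefore $\kappa=\rho$.
\end{proof}

\begin{lemma}\label{P1}
$\tM\subset H[P_1^{-1}]$.
\end{lemma}
\begin{proof}
Once $P_1$ is inverted, the series $P'$ is invertible. By \eqref{sl2b}, the series
\[
\widetilde\Pi:=2(J'-T)/P'=\Pi-B\gamma'/P'
\]
has coefficients in $H[P_1^{-1}]$. Let $\cR\subset H[P_1^{-1}]$ be generated by $x_0$, $b_0$, $P_1^{-1}$ and the coefficients of $P,B,\widetilde\Pi$.
Then $\tG[P_1^{-1}]$ is the exterior algebra over $\cR$ on $\gamma_0,\gamma_1,\ldots$. In it,
\begin{equation}\label{En}
E_n=(n+1)\,x_0^2\,\gamma_{n+1}+(n+\tfrac12)\,P_1\gamma_n+(\text{an $\cR$-linear combination of }\gamma_0,\ldots,\gamma_{n-1}).
\end{equation}

Let $u\in\tM$. By \eqref{En}, the elements $\gamma_0,E_0,E_1,\ldots$ are free exterior generators over $\cR[x_0^{-1}]$. The derivation
$\partial/\partial c_0$ kills $\cR$, the $E_n$ and $u$, and sends $\gamma_0$ to $x_0^{-1}$. So $x_0^mu\in\cR[E_0,E_1,\ldots]$ for some $m$. Again by
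\eqref{En}, the $E_n$ are free exterior generators over $\cR/(x_0)$. Hence an element of $\cR[E_0,E_1,\ldots]$ which is divisible by $x_0$ in
$\tG[P_1^{-1}]$ has all its coefficients divisible by $x_0$. Applying this $m$ times gives $u\in\cR[E_0,E_1,\ldots]\subset H[P_1^{-1}]$.
\end{proof}

\begin{proposition}\label{rk1}
For $\frg=\fsl_2$, we have $H(\frB)=\tM$.
\end{proposition}
\begin{proof}
We know that $H\subset\tM$. Let $u\in\tM$, and consider the ideal $\{h\in H:hu\in H\}$. It contains a power of $x_0$, by Proposition \ref{iwa}. It
contains a power of $y_0$, by the symmetry $X\leftrightarrow Y$, $b\mapsto-b$ of $C(\frB)$. It contains a power of $P_1$, by Lemma \ref{P1}. The
coefficient of $z^2$ in $J^2=PU$ gives the relation
\[
J_1^2=x_0^2\,U_2+P_1U_1+y_0^2\,P_2-2x_0y_0\,J_2
\]
in $H$. So the ideal contains a power of $J_1$ as well. Thus $h=x_0^mu\in H$ and $J_1^mh\in x_0^mH$, for some $m$. Since $H$ is free over
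$\bC[x_0,J_1]$, it follows that $h\in x_0^mH$, and so $u\in H$.
\end{proof}

\para{The general case.}\label{gen}
If $\frg$ is abelian, then $H(\frB)=\cF^\circ$ and $\tG=\cF$, so there is nothing to prove. Otherwise, let $\frB_\alpha$ and $\tG_\alpha$ be the
analogues of $\frB$ and $\tG$ for $\frg_\alpha\cong\fsl_2\oplus\ker\alpha$. Proposition \ref{rk1} and the K\"unneth formula give
$H(\frB_\alpha)=\cF^\circ\cap\tG_\alpha$.

The $P_i$ are polynomials in the basic invariants of the reflection in $\alpha$, with Jacobian a non-zero multiple of $\Delta_\alpha$. By the chain rule,
the two systems of generators \eqref{coords} are related by a triangular substitution, which is invertible when $\Delta_\alpha$ is. So
$\tG[\Delta_\alpha^{-1}]=\tG_\alpha[\Delta_\alpha^{-1}]$. Lemma \ref{loc} now gives
\[
H(\frB)[\Delta_\alpha^{-1}]=H(\frB_\alpha)[\Delta_\alpha^{-1}]=\cF^\circ[\Delta_\alpha^{-1}]\cap\tG[\Delta_\alpha^{-1}].
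\]
The polynomials $\Delta_\alpha$ have no common factor, so every free $\cO$-module $N$ satisfies $N=\bigcap_\alpha N[\Delta_\alpha^{-1}]$. This applies to
$\cF^\circ$, to $\tG$ and, by Proposition \ref{iwa}, to $H(\frB)$. Intersecting over $\alpha$ gives $H(\frB)=\cF^\circ\cap\tG=\tM$. Theorems \ref{B} and
\ref{C} are proved. \qed

\para{The two specialisations.}\label{checks}
It remains to justify Remark \ref{special}. Let $N$ be the $\cO$-algebra generated by the coefficients of the $P_i(x)$ of positive $z$-weight and by
the coefficients of the $dP_i(x)(c')$. It is free on these generators, by the triangularity used in \eqref{two}. For $\fsl_2$, the part of $H$ of
$s$-degree zero contains $N$ and lies in $N[x_0^{-1}]$. By the proof of Lemma \ref{P1}, it also lies in $N[P_1^{-1}]$. So it equals $N$. In general, the
chain rule identifies $N[\Delta_\alpha^{-1}]$ with its analogue for $\frg_\alpha$, and the argument of \eqref{gen} shows that $N$ is the part of $H(\frB)$
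of $s$-degree zero. Taking $W$-invariants replaces $\cO$ by $\cO^W$, and gives Theorem B of \cite{FGT}.

In $z$-weight zero, $\frh$-invariance excludes from $C(\frB)$ all letters except $x_0,y_0,b_0$. So $H(\frB)$ is $\bC[x_0,y_0,b_0]$ in that weight, and
Proposition \ref{descent} gives $H^\bullet(\frg[s,t],\frg)=\bC[x_0,y_0,b_0]^W$.

\appendix
\section{Proof of Lemma \ref{square}}
Adjoin odd letters $c^i$ for $i\in I_0$, and put $b^{\bar\imath}=\partial/\partial c^i$. The brackets in \eqref{ops} now hold for all indices. Define normal
ordering by placing indices in $I_+$ on the left and indices in $I_-$ on the right, and by symmetrising, in the graded sense, the factors with indices in
$I_0$. Let $\widetilde\cQ$ be the normally ordered sum \eqref{BRST}, with no terms omitted.

Since $\frl$ is reductive, $\sum_{j\in I_0}f_{ij\bar\jmath}=0$, so the order of the factors with indices in $I_0$ does not matter. Therefore
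\[
\widetilde\cQ=\cQ+\sum_{i\in I_0}c^i\theta_i+\sum_{i\in I_0}M_i\,b^i,
\]
where the $M_i$ are quadratic in $c$, and the $\theta_i$ are the normally ordered bilinears generating the action of $\frl$ on the original letters. (The
operators $X^j,Y^j$ with $e_j\in\fre$ do not occur in $\theta_i$, because $\fre$ is central in $\frl$.) Both sums kill $K(\fre)$, and $\cQ$ preserves it. So it is
enough to prove that $\widetilde\cQ^2=0$.

We expand the square by Wick's formula; on a given polynomial, all the sums are finite. Put $\nu_i=1,\frac12,0$ for $i\in I_-,I_0,I_+$ respectively. The
contractions are
\[
\langle b^ic^{\bar\imath}\rangle=\langle c^ib^{\bar\imath}\rangle=\langle Y^iX^{\bar\imath}\rangle=\nu_i,\qquad\langle X^iY^{\bar\imath}\rangle=-\nu_i .
\]
The term with no contraction vanishes, as it is the square of an odd element. Three contractions are impossible, as there are more factors $c$ than $b$.

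\para{One contraction.}
Since $\nu_i+\nu_{\bar\imath}=1$, these terms add up to the normal ordering of
\[
\tfrac12\bigl([c,c],[c,b]\bigr)+\tfrac12\bigl([c,c],[X,Y]\bigr)-\bigl([c,X],[c,Y]\bigr).
\]
The first term vanishes because $[c,[c,c]]=0$. The other two cancel, by invariance of the form and the identity $[c,[c,Y]]=\frac12[[c,c],Y]$.

\para{Two contractions.}
In a product of two terms $\frac12ccb$, each $b$ must be contracted with one of the two factors $c$ of the other term. The four choices cancel the factor
$\frac14$, and leave
\[
\sum\nu_j\nu_k\,f_{ijk}\,f_{i'\bar k\bar\jmath}\;c^ic^{i'} .
\]
In a product of two terms $cXY$, each $X$ is contracted with the $Y$ of the other term. This gives the same sum with the opposite sign. A term $ccb$ and a term
$cXY$ admit only one contraction. Hence $\widetilde\cQ^2=0$. \qed

\end{document}
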